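\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{{\bf 1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\I}{{\rm I}}
\newcommand{\II}{{\rm II}}
\newcommand{\pf}{\noindent{\bf Proof:} \,}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmn}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf A Converse to Zhu's Theorem and a Sharp Bound\\[3pt] for the $C_2$ Condition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a simple vertex operator algebra of CFT type whose own trace
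functions are modular invariant is $C_2$ co-finite. We assume neither
rationality, nor unitarity, nor finite generation. In fact every vector of
weight greater than $c/4$ lies in $C_2(V)$, where $c$ is the central charge.
This bound holds for all holomorphic $C_2$ co-finite vertex operator algebras
of CFT type and is attained for every possible $c$. As an application we
determine $C_2(V)$ for the moonshine module.
\end{abstract}

\section{Introduction}

For a vertex operator algebra $V$, let $C_2(V)$ be the span of the vectors
$a_{-2}b$. Zhu \cite{Z} introduced the condition $\dim V/C_2(V)<\infty$ as a
technical hypothesis in his proof that trace functions are modular. It has
since become the basic finiteness condition of the subject. Gaberdiel and
Neitzke \cite{GN} showed that it gives a small spanning set for $V$. Buhl
\cite{Bu} did the same for weak modules, and this led to the theorem that
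rational $C_2$ co-finite algebras of CFT type are regular \cite{ABD}.

Two questions are left open by this theory. The first is whether Zhu's
hypothesis is necessary. In physics one imposes modular invariance itself as
an axiom, as in \cite{S}, and it is not clear that this gives the same class
of algebras. Li \cite{L2} derived the $C_2$ condition from regularity. McRae
\cite{Mc} and Wang and Yang \cite{WY} derived rigidity and rationality from
modularity of trace functions, but they assume the $C_2$ condition.

The second question is how large $V/C_2(V)$ can be. The spanning sets of
\cite{GN} and \cite{Bu} depend on the highest weight which occurs in this
quotient, and they give no control over it. The quotient has been studied in
examples \cite{GG}. There have also been attempts to read off relations in it
from modular differential equations \cite{G,GK}. We know of no earlier
explicit bound in terms of the central charge.

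In this paper we answer both questions in the holomorphic setting, where the
trace functions of $V$ transform into themselves. Let $V$ be simple and of CFT
type, with central charge $c$, and suppose that its trace functions are
invariant under $\tau\mapsto-1/\tau$. We prove that
$$V(h)\subseteq C_2(V)\qquad\mbox{for all }h>c/4 .$$
In particular $V$ is $C_2$ co-finite and has a finite set of strong
generators. The bound $c/4$ cannot be lowered for any $c$. If $V(1)=0$, it
improves to $c/4-2$. The same argument gives a new spanning set: modulo
Virasoro descendants, $V(h)$ is spanned by products of two vectors whose
weights add up to at most $h/2+c/8$.

Together with \cite{WY}, this shows that modular invariance holds if and only
if every weak module is a direct sum of copies of $V$. It also determines
$V/C_2(V)$ for the moonshine module, and for any other holomorphic $C_2$
co-finite algebra of CFT type with $c=24$ and $V(1)=0$. The dimension is
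$864299971$.

The proof is a count of zeros. We evaluate a two point function on the torus
at a half period and obtain a homogeneous polynomial in two variables. If one
of the two vectors is orthogonal to $C_2(V)$, then, after a correction by the
Virasoro operator $L(2)$, this polynomial vanishes to high order at one cusp.
It does not vanish at the other cusp, so its degree bounds the weight of the
vector.

The function we use can be viewed as a four point function of flip twisted
modules for $V\otimes V$ \cite{BDM,Gu}. Such twist fields were used to study
extremal theories in \cite{GY}, and Longo and Xu \cite{LX} used the same
orbifold to prove finiteness theorems for conformal nets. Proofs of the $C_2$
condition for orbifolds, by Miyamoto \cite{Mi} and Riesen \cite{R}, also work
with correlation functions modulo $C_2$ type subspaces. These papers are the
closest in spirit to ours, although we use none of their results.

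We do not prove a converse to Zhu's theorem for algebras whose trace functions
mix with those of other modules. Nor do we prove that rationality implies the
$C_2$ condition.

The paper is arranged as follows. The second section fixes notation and
recalls the results we need. The third section studies two point functions at
half periods. The fourth section contains the spanning set and the main
theorem. The last section gives applications.

\section{Preliminaries}

We use \cite{FHL} and \cite{FLM} for the basic theory of vertex operator
algebras (VOAs). We write $Y(a,z)=\sum a_nz^{-n-1}$ and
$Y(\omega,z)=\sum L(n)z^{-n-2}$.

\begin{de}
A VOA is of CFT type if $V=\bigoplus_{n\geq0}V(n)$ and $V(0)=\C\one$. It is
holomorphic if it is rational and $V$ is its only irreducible module.
\end{de}

All VOAs in this paper are simple, of CFT type, and different from $\C\one$.
The weight spaces $V(n)$ are finite dimensional, as part of the definition of
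a VOA. For homogeneous $a$ we put $J_k(a)=a_{\wt(a)-1+k}$, and we extend $J_k$
linearly. This operator lowers weights by $k$. We write $o(a)=J_0(a)$.

We will use three standard properties of $C_2(V)$:
\begin{equation}\label{c2facts}
a_{-n}b\in C_2(V)\ \ (n\geq2),\qquad L(-1)V\subseteq C_2(V),\qquad
a_{-1}C_2(V)\subseteq C_2(V).
\end{equation}

A bilinear form on $V$ is invariant if
\begin{equation}\label{inv}
(Y(a,z)b,b')=\bigl(b,Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})b'\bigr).
\end{equation}
Such a form is symmetric, and $L(n)$ is adjoint to $L(-n)$. In particular,
different weight spaces are orthogonal.

\begin{thm}\label{li}{\rm\cite{L1}}
If $L(1)V(1)=0$, then $V$ has a nondegenerate invariant form with
$(\one,\one)=1$.
\end{thm}

Next we recall Zhu's change of coordinates. Put
$$Y[a,z]=Y(e^{zL(0)}a,e^z-1)=\sum_n a[n]z^{-n-1}.$$

\begin{thm}{\rm\cite[Section 4.2]{Z}, \cite{H1}}
There is an operator
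$$R=\exp\Bigl(\frac12L(1)-\frac1{12}L(2)+\sum_{n\geq3}\alpha_nL(n)\Bigr),$$
with constants $\alpha_n$ independent of $V$, such that
$R(a_nb)=(Ra)[n](Rb)$ for all $a,b\in V$ and $n\in\Z$.
\end{thm}

For $v\in V$ and $q=e^{2\pi i\tau}$, the trace function of $v$ is
$$Z(v,\tau)=\tr_V\,o(Rv)\,q^{L(0)-c/24}.$$

\begin{de}
$V$ is modular invariant if, for all $k$ and all $v\in V(k)$, the series
$Z(v,\tau)$ converges on the upper half plane and
$$Z(v,-1/\tau)=\tau^kZ(v,\tau).$$
\end{de}

\begin{thm}\label{zhu}{\rm\cite{Z,DLM}}
A holomorphic $C_2$ co-finite VOA is modular invariant.
\end{thm}

The cited papers give the transformation law up to a constant factor. Taking
$v=\one$ and $\tau=i$ shows that the factor is $1$.

Let $\varphi=\prod_{n\geq1}(1-q^n)$, and put
$$f(v)=\varphi^c\,\tr_V\,o(Rv)\,q^{L(0)}=\eta(\tau)^cZ(v,\tau).$$

\begin{lem}\label{forms}
Let $V$ be modular invariant. Then $c$ is a positive multiple of $8$. For
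$v\in V(k)$, the series $f(v)$ is a holomorphic modular form of weight $k+c/2$
for $SL_2(\Z)$. Moreover $V$ has a nondegenerate invariant form.
\end{lem}

\pf The map $\tau\mapsto-1/(\tau+1)$ has order three, and it multiplies the
nonzero function $Z(\one,\tau)$ by $e^{-2\pi ic/24}$. Hence $c\in8\Z$. So
$\eta(-1/\tau)^c=\tau^{c/2}\eta(\tau)^c$. Since $f(v)$ is a power series in
$q$, it is a holomorphic modular form of weight $k+c/2$. As $f(\one)$ has
constant term $1$, we have $c\geq0$. If $c=0$, then $f(\one)=1$ and
$V=\C\one$, which we have excluded.

Let $v\in V(1)$. Then $f(v)$ has odd weight, so it is zero. Its constant term
is the scalar by which $o(v+\frac12L(1)v)$ acts on $\one$, and $o(v)\one=0$.
Thus $L(1)v=0$, and Theorem \ref{li} applies. \qed

\section{Two Point Functions at Half Periods}

In this section and the next, $V$ is modular invariant. Our first aim is to
attach a polynomial to each pair of vectors. We then describe two ways of
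expanding this polynomial in $q$.

Let $\wp(z)$ be the Weierstrass function of the lattice $2\pi i(\Z+\Z\tau)$.
With $x=e^z$, we have
\begin{equation}\label{wp}
\wp=\frac1{12}+\sum_{n\in\Z}\frac{q^nx}{(1-q^nx)^2}
-2\sum_{n\geq1}\frac{q^n}{(1-q^n)^2}.
\end{equation}
It satisfies $\wp'^2=4\wp^3-g_2\wp-g_3$, where $g_2=E_4/12$ and
$g_3=-E_6/216$. Here $E_k$ is the Eisenstein series with constant term $1$.
We give $\wp,\wp',g_2,g_3$ the weights $2,3,4,6$.

For $m\geq1$ put
$$P_{m+1}=\frac1{m!}\sum_{k\geq1}
\frac{k^mx^{-k}+(-1)^{m+1}k^mq^kx^k}{1-q^k}.$$
In the region $1<|x|<|q|^{-1}$ this converges to
$\frac1{m!}(-\partial_z)^{m-1}(\wp-E_2/12)$. Let $\gamma_m$ be the constant
term of this function in its Laurent expansion at $z=0$, and put
$\wp_{m+1}=P_{m+1}-\gamma_m$. Then $\wp_2=\wp$, and each $\wp_{m+1}$ is a
homogeneous polynomial of weight $m+1$ in $\wp,\wp',g_2,g_3$.

\begin{de}
The two point function of $a,b\in V$ is the formal series
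\begin{align}
T(a,b)&=\tr_V\,Y(x^{L(0)}a,x)Y(b,1)\,q^{L(0)}\nonumber\\
&=\sum_{m,n\geq0}x^{m-n}q^m\,\tr_{V(m)}J_{n-m}(a)J_{m-n}(b).\label{T}
\end{align}
\end{de}

The following identities of formal series hold in every VOA. They need no
finiteness hypothesis.

\begin{prop}{\rm\cite[Section 4.3]{Z}}\label{rec}
For $a,b\in V$,
\begin{align*}
T(a,b)&=\tr\,o(a)o(b)q^{L(0)}+\sum_{m\geq1}P_{m+1}\,\tr\,o(a[m]b)q^{L(0)},\\
\tr\,o(a)o(b)q^{L(0)}&=\tr\,o(a[-1]b)q^{L(0)}
-\sum_{m\geq1}\gamma_m\,\tr\,o(a[m]b)q^{L(0)}.
\end{align*}
\end{prop}

We apply this to $Ra$ and $Rb$ and combine the two identities. The result is
\begin{equation}\label{ell}
\varphi^c\,T(Ra,Rb)=f(a_{-1}b)+\sum_{m\geq1}\wp_{m+1}\,f(a_mb),
\end{equation}
where the sum is finite.

We evaluate this identity at two half periods.

\medskip
\noindent{\bf Evaluation I.} Substitute $x=q^{-1/2}$. The term of (\ref{T})
with indices $m,n$ becomes a multiple of $q^{(m+n)/2}$, so we get a power
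series in $q^{1/2}$. The same substitution in $\wp_{m+1}$ gives the expansion
of its value at $z=-\pi i\tau$.

\medskip
\noindent{\bf Evaluation II.} By (\ref{ell}), the coefficient of each power of
$q$ in $T(a,b)$ is the expansion in $|x|>1$ of a rational function with poles
only at $0,1,\infty$. Evaluate these rational functions at $x=-1$. For
$\wp_{m+1}$ this gives the expansion of its value at $z=\pi i$.

\medskip
We indicate the two evaluations by superscripts $\I$ and $\II$. Now let $p$
and $d$ be variables of weights $2$ and $4$. At either half period we evaluate
them by the rule
$$p=\wp,\qquad d=3\wp^2-g_2/4 .$$
From (\ref{wp}) and $E_4=1+240q+\cdots$ we find
\begin{align}
p^{\I}&=\tfrac1{12}+2q^{1/2}+O(q),& d^{\I}&=q^{1/2}+O(q),\label{expI}\\
p^{\II}&=-\tfrac16\bigl(1+24q+O(q^2)\bigr),&
d^{\II}&=\tfrac1{16}\bigl(1-16q+O(q^2)\bigr).\label{expII}
\end{align}

\begin{lem}\label{poly}
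For homogeneous $a,b\in V$ there is a polynomial $\Phi_{a,b}\in\C[p,d]$,
homogeneous of weight $\wt(a)+\wt(b)+c/2$, such that
$$\Phi_{a,b}^{\I}=\varphi^c\,T(Ra,Rb)^{\I},\qquad
\Phi_{a,b}^{\II}=\varphi^c\,T(Ra,Rb)^{\II}.$$
\end{lem}

\pf By Lemma \ref{forms}, $f(a_mb)$ is a homogeneous polynomial in $g_2,g_3$
of weight $\wt(a)+\wt(b)-m-1+c/2$. So the right side of (\ref{ell}) is a
homogeneous polynomial in $\wp,\wp',g_2,g_3$ of the stated weight. At every
half period we have
$$\wp=p,\qquad\wp'=0,\qquad g_2=12p^2-4d,\qquad g_3=-8p^3+4pd .$$
Substituting these gives $\Phi_{a,b}$. \qed

The same polynomial serves for both evaluations. This is where modular
invariance is used, and it lets us play one evaluation against the other. The
next lemma shows that Evaluation I detects divisibility by $d$.

\begin{lem}\label{div}
Let $\Psi\in\C[p,d]$ be homogeneous. If $\Psi^{\I}=O(q^{\Delta/2})$ for an
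integer $\Delta\geq0$, then $d^\Delta$ divides $\Psi$.
\end{lem}

\pf We may assume $\Psi\neq0$. Write $\Psi=d^N\Psi_1$ with $\Psi_1$ not
divisible by $d$. By homogeneity, $\Psi_1(p,0)$ is a nonzero multiple of a
power of $p$. By (\ref{expI}), $\Psi_1^{\I}$ has a nonzero constant term. So
$\Psi^{\I}$ has order exactly $N/2$, and $N\geq\Delta$. \qed

The constant term in Evaluation II is a vacuum expectation value, which we now
compute.

\begin{lem}\label{vac}
Let $a\in V(w)$ with $L(1)a=0$. Let $b\in\bigoplus_{n\leq w}V(n)$. Then the
coefficient of $q^0$ in $T(a,b)$ is the expansion of
$$\frac{(-x)^w}{(x-1)^{2w}}\,(a,b).$$
Its value at $x=-1$ is $4^{-w}(a,b)$.
\end{lem}

\pf By (\ref{inv}), the coefficient is
\begin{align*}
x^w\bigl(\one,Y(a,x)e^{L(-1)}b\bigr)
&=(-1)^wx^{-w}\bigl(e^{x^{-1}L(-1)}a,\,e^{L(-1)}b\bigr)\\
&=(-1)^wx^{-w}\sum_{k,l\geq0}\frac{x^{-k}}{k!\,l!}
\bigl(L(1)^lL(-1)^ka,\,b\bigr).
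\end{align*}
The terms with $l>k$ vanish because $L(1)a=0$. Those with $l<k$ vanish because
$b$ has no component of weight greater than $w$. Finally,
$$L(1)^kL(-1)^ka=k!\,(2w)(2w+1)\cdots(2w+k-1)\,a .$$
So the sum is $(1-x^{-1})^{-2w}(a,b)$. \qed

\section{A Spanning Set and the $C_2$ Condition}

To show that a set of vectors spans $V(h)$, we show that no nonzero vector is
orthogonal to it. We begin by measuring how little such a vector can do on the
low weight spaces of $V$.

\begin{de}
A vector $u\in V$ has depth at least $\Delta$ if the map
$J_{n-m}(u):V(n)\rightarrow V(m)$ is zero whenever $m+n<\Delta$.
\end{de}

By (\ref{T}), if $u$ has depth at least $\Delta$, then
\begin{equation}\label{order}
T(u,b)^{\I}=O(q^{\Delta/2})\qquad\mbox{for all }b\in V.
\end{equation}

\begin{lem}\label{depth}
Suppose $u$ is orthogonal to all products $a_lb$ with $l\in\Z$ and
$\wt(a)+\wt(b)<\Delta$. Then $u$ has depth at least $\Delta$.
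\end{lem}

\pf Let $a\in V(m)$ and $b\in V(n)$ with $m+n<\Delta$. Skew symmetry and
(\ref{inv}) give
\begin{align}
(a,Y(u,z)b)&=\bigl(e^{zL(1)}a,\,Y(b,-z)u\bigr)\nonumber\\
&=\bigl(Y(e^{-zL(1)}(-z^{-2})^{L(0)}b,-z^{-1})\,e^{zL(1)}a,\,u\bigr).
\label{flip}
\end{align}
Each coefficient on the right is a linear combination of numbers $(b'_la',u)$
with $\wt(a')\leq m$ and $\wt(b')\leq n$. These are zero. The lemma follows
because the form is nondegenerate on $V(m)$. \qed

Let $K$ be the orthogonal complement of $C_2(V)$ in $V$. It is a graded
subspace, and $K\cap V(h)$ is dual to the weight $h$ part of $V/C_2(V)$. Also
put
$$P=\{u\in V: L(n)u=0\mbox{ for }n=1\mbox{ and for all }n\geq3\}.$$
The relation $[L(n),L(2)]=(n-2)L(n+2)$ shows that $L(2)P\subseteq P$. It
follows that
\begin{equation}\label{RonP}
Ru=e^{-L(2)/12}u\qquad\mbox{for }u\in P .
\end{equation}

\begin{lem}\label{small}
We have $K\subseteq P$ and $L(2)K\subseteq K$. Every $u\in K\cap V(h)$ has
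depth at least $h$.
\end{lem}

\pf By (\ref{c2facts}), $L(-n)V\subseteq C_2(V)$ for $n=1$ and for $n\geq3$.
Also $L(-2)=\omega_{-1}$ preserves $C_2(V)$. Taking adjoints proves the first
two claims.

Suppose $\wt(a)+\wt(b)<h$ and $a_lb$ has weight $h$. Then
$l=\wt(a)+\wt(b)-1-h\leq-2$, so $a_lb\in C_2(V)$. Thus Lemma \ref{depth}
applies with $\Delta=h$. \qed

A vector of $K$ need not be primary. The operator $R$ then mixes it with the
vectors $L(2)^iu$, which may have smaller depth. The following proposition
corrects for this. It is the key step of the paper.

\begin{prop}\label{key}
Let $u\in P\cap V(h)$ be nonzero. Put $u^i=L(2)^iu$, and let $j$ be the
largest index with $u^j\neq0$. Suppose that $u^i$ has depth at least
$\Delta-2i$ for $0\leq i\leq j$, where $\Delta\geq0$ is an integer. Choose
$v\in V(h-2j)$ with $(u^j,v)=1$, and define
$$\Psi=\sum_{i=0}^j\frac1{i!}\,p^{j-i}\Bigl(p^2-\frac d6\Bigr)^i\,
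\Phi_{u^i,v}\in\C[p,d].$$
Then the following hold.

1) $\Psi$ is homogeneous of weight $2h+c/2$ and is divisible by $d^\Delta$.

2) $\Psi^{\II}$ has constant term $C=32^{-j}\,4^{2j-h}/j!$, so $\Psi\neq0$.

3) If $V(1)=0$, then
$\Psi^{\II}=C\bigl(1+(\frac{176}3j-c)q+O(q^2)\bigr)$.

\noindent In particular, $\Delta\leq h/2+c/8$.
\end{prop}

\pf By Lemma \ref{poly}, the $i$th summand has weight
$$2(j-i)+4i+(h-2i)+(h-2j)+c/2=2h+c/2 .$$

Put
$$s=p^2-\frac d6-\frac p{12}.$$
All $u^i$ lie in $P$, so $Ru^i=\sum_l(-1/12)^lu^{i+l}/l!$ by (\ref{RonP}). The
binomial theorem gives
$$\sum_{i=0}^j\frac1{i!}\,p^{j-i}\Bigl(p^2-\frac d6\Bigr)^iRu^i
=\sum_{i=0}^j\frac1{i!}\,p^{j-i}s^i\,u^i .$$
By Lemma \ref{poly}, we therefore have in both evaluations
\begin{equation}\label{psi}
\Psi=\varphi^c\sum_{i=0}^j\frac1{i!}\,p^{j-i}s^i\;T(u^i,Rv).
\end{equation}
From (\ref{expI}) and (\ref{expII}) we compute
\begin{align*}
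s^{\I}&=\Bigl(\frac1{144}-\frac1{144}\Bigr)
+\Bigl(\frac13-\frac16-\frac16\Bigr)q^{1/2}+O(q)=O(q),\\
s^{\II}&=\frac1{32}+\frac{11}6\,q+O(q^2)
=\frac1{32}\Bigl(1+\frac{176}3q+O(q^2)\Bigr).
\end{align*}

Consider Evaluation I. In the $i$th term of (\ref{psi}), the factor $s^i$ is
$O(q^i)$. By (\ref{order}), the factor $T(u^i,Rv)$ is $O(q^{(\Delta-2i)/2})$.
So $\Psi^{\I}=O(q^{\Delta/2})$, and Lemma \ref{div} proves 1).

Now consider Evaluation II. The vector $Rv$ is $v$ plus terms of lower weight,
and $u^i$ has weight $h-2i\geq\wt(v)$. By Lemma \ref{vac}, the constant term
of $T(u^i,Rv)^{\II}$ is $0$ for $i<j$, and it is $4^{2j-h}$ for $i=j$. This
proves 2).

If $V(1)=0$, the series $T(u^i,Rv)$ has no term in $q^1$. Then
$$\Psi^{\II}=\varphi^c\,(s^{\II})^j\,4^{2j-h}/j!+O(q^2).$$
Since $\varphi^c=1-cq+O(q^2)$, this proves 3).

Finally, a nonzero polynomial of weight $2h+c/2$ can be divisible by
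$d^\Delta$ only if $4\Delta\leq2h+c/2$. \qed

\begin{rem}\rm
As an example, let $V$ be the $E_8$ lattice VOA and let $u=\omega$. Then
$h=\Delta=2$, $j=1$, $u^1=4\cdot\one$ and $v=\one/4$. Here $f(\one)=E_4$ and
$f(\omega)=-E_6/3$, so
$$\Psi=18p\,(-8p^3+4pd)+\Bigl(p^2-\frac d6\Bigr)(144p^2-48d)=8d^2 .$$
This is divisible by $d^2$, and its constant term in Evaluation II is $1/32$,
as the proposition requires.
\end{rem}

The case $j=0$ of the proposition gives our spanning set.

\begin{thmn}\label{span}
Let $V$ be a simple modular invariant VOA of CFT type. Then $V(h)$ is spanned
by $L(-1)V(h-1)$, by $L(-2)V(h-2)$, and by the products $a_lb$ of weight $h$
with
$$\wt(a)+\wt(b)\leq\frac h2+\frac c8 .$$
\end{thmn}

\pf Suppose that a nonzero $u\in V(h)$ is orthogonal to all of these vectors.
Then $L(1)u=L(2)u=0$, so $L(n)u=0$ for all $n\geq1$. By Lemma \ref{depth}, $u$
has depth at least $\Delta=\lfloor h/2+c/8\rfloor+1$. This contradicts
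Proposition \ref{key}. \qed

So a field of large weight can always be built from Virasoro descendants and
pairs of fields of about half the total weight. We now come to the main
theorem.

\begin{thmn}\label{main}
Let $V$ be a simple modular invariant VOA of CFT type, with central charge
$c$. Then
$$V(h)\subseteq C_2(V)\qquad\mbox{for all }h>c/4 .$$
In particular, $V$ is $C_2$ co-finite. If $V(1)=0$, then
$V(h)\subseteq C_2(V)$ for all $h>c/4-2$.
\end{thmn}

By Theorem \ref{zhu}, these bounds hold for every holomorphic $C_2$ co-finite
VOA of CFT type.

\medskip
\pf Suppose that $V(h)$ is not contained in $C_2(V)$. Then there is a nonzero
$u\in K\cap V(h)$. By Lemma \ref{small}, $u$ lies in $P$, and $L(2)^iu$ lies
in $K\cap V(h-2i)$ and so has depth at least $h-2i$. Proposition \ref{key}
applies with $\Delta=h$. It gives $h\leq h/2+c/8$, that is, $h\leq c/4$.

Now assume $V(1)=0$, and suppose that $h=c/4-r$ with $r=0$ or $r=1$. The
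polynomial $\Psi/d^h$ has weight $2r$. So $\Psi$ is a nonzero multiple of
$p^rd^h$. By (\ref{expII}), the ratio of the coefficients of $q^1$ and $q^0$
in $\Psi^{\II}$ is
$$24r-16h=40r-4c .$$
Comparing with part 3) of Proposition \ref{key}, we obtain
$$9c+176j=120r .$$
Here $j\geq0$ is an integer and $c$ is a positive multiple of $8$. This forces
$r=1$ and $j=0$, so $9c=120$, which is impossible. Hence $h\leq c/4-2$. \qed

\begin{prop}\label{sharp}
For every positive multiple $c$ of $8$, there is a holomorphic $C_2$ co-finite
VOA of central charge $c$ with $V(c/4)\not\subseteq C_2(V)$.
\end{prop}

\pf Let $U$ be the $E_8$ lattice VOA. We have $C_2(U)\cap U(2)=L(-1)U(1)$.
This space is orthogonal to $\omega$, while $(\omega,\omega)=4$. So
$\omega\notin C_2(U)$.

For any two VOAs,
$$(a\otimes a')_{-2}(b\otimes b')=\sum_{l+l'=-3}a_lb\otimes a'_{l'}b',$$
and in each term $l\leq-2$ or $l'\leq-2$. It follows that
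$U^{\otimes k}/C_2(U^{\otimes k})$ maps onto $(U/C_2(U))^{\otimes k}$. Thus
$\omega^{\otimes k}$ is not in $C_2(U^{\otimes k})$. It has weight $2k$, and
the central charge is $8k$. \qed

\section{Additional Results}

We first characterize modular invariance in terms of modules. For this we use
a theorem from a recent preprint of Wang and Yang. Nothing else in this paper
depends on it.

\begin{thm}\label{wy}{\rm\cite[Main Theorem 6.22]{WY}}
Let $V$ be a simple $C_2$ co-finite VOA. Suppose that the transform of its
trace function $Z(v,\tau)$ under $\tau\mapsto-1/\tau$ is a linear combination,
with coefficients independent of $v$, of the trace functions of irreducible
ordinary modules. Then $V$ is rational.
\end{thm}

\begin{cor}\label{equiv}
For a simple VOA $V$ of CFT type, the following are equivalent.

1) $V$ is modular invariant.

2) $V$ is holomorphic and $C_2$ co-finite.

3) Every weak $V$ module is a direct sum of copies of $V$.
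\end{cor}

\pf Regularity is equivalent to rationality together with the $C_2$ condition
\cite{ABD,L2}, so 2) and 3) are equivalent. Theorem \ref{zhu} shows that 2)
implies 1).

Assume 1). Then $V$ is $C_2$ co-finite by Theorem \ref{main}, and so it is
rational by Theorem \ref{wy}. It is self-dual by Lemma \ref{forms}. The trace
functions of inequivalent irreducible modules are linearly independent
\cite{Z}. So by 1), the vacuum row of the $S$-matrix is zero off the diagonal.
But every entry of this row is nonzero, by Huang's work on the Verlinde
conjecture \cite{H2}. Hence $V$ is the only irreducible module. \qed

Thus a holomorphic VOA of CFT type is $C_2$ co-finite exactly when it is
modular invariant. This last statement needs only Theorems \ref{zhu} and
\ref{main}.

Next we make the known spanning sets explicit. Following \cite{Bu}, let $X$ be
a set of homogeneous vectors which, together with $\one$, represents a basis
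of $V/C_2(V)$.

\begin{cor}
Let $V$ be modular invariant. Then every element of $X$ has weight at most
$c/4$, and $V$ is spanned by the vectors
$$x^1_{-n_1}x^2_{-n_2}\cdots x^k_{-n_k}\one,\qquad
x^i\in X,\quad n_1>n_2>\cdots>n_k>0 .$$
In the module spanning set of \cite[Theorem 1]{Bu}, each nonnegative mode
occurs at most $c/2-1$ times.
\end{cor}

\pf The first sentence follows from Theorem \ref{main} and the spanning set of
\cite{GN}. In \cite{Bu} a nonnegative mode occurs at most $Q-1$ times, where
$Q=\max\{N,2B-1\}+1$. Here $B$ is the largest weight of an element of $X$, and
$N$ is a weight from which on all of $V$ lies in $C_2(V)$. We have
$B\leq c/4$, and we may take $N=c/4+1$. Since $c\geq8$, this gives
$Q\leq c/2$. \qed

Our last result applies to the moonshine module \cite{FLM}. The proof makes no
use of the Monster, so it applies as well to any other algebra with the same
numerical data. Recall that $V/C_2(V)$ is a commutative algebra under the
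product $a_{-1}b$.

\begin{cor}\label{moon}
Let $V$ be modular invariant with $c=24$ and $V(1)=0$. Then
$$C_2(V)=L(-1)V+\bigoplus_{n\geq5}V(n).$$
The graded dimension of $V/C_2(V)$ is
$$1+196884\,t^2+21296876\,t^3+842806210\,t^4,$$
and its total dimension is $864299971$. As an algebra it is generated by its
elements of weights $2$ and $3$.
\end{cor}

\pf By Theorem \ref{main}, $V(n)\subseteq C_2(V)$ for $n\geq5$. If $a$ and $b$
have positive weight, then $a_{-2}b$ has weight at least $5$. So in weights at
most $4$, the space $C_2(V)$ is spanned by the vectors $a_{-2}\one=L(-1)a$.
This proves the first formula.

The form $f(\one)$ has weight $12$, so it is determined by $\dim V(0)$ and
$\dim V(1)$. This gives the dimensions $196884$, $21493760$ and $864299970$
for $V(2)$, $V(3)$ and $V(4)$. The operator $L(-1)$ is injective in positive
weights, and the graded dimension follows.

It remains to show that $V(4)$ is spanned, modulo $C_2(V)$, by the products
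$a_{-1}b$ with $a,b\in V(2)$. Suppose that a nonzero $u\in K\cap V(4)$ is
orthogonal to all of them. Taking $a=\omega$ shows that $L(2)u=0$. So
Proposition \ref{key} applies with $j=0$ and $\Delta=4$. It gives
$$\Psi=d^4(\alpha p^2+\beta d),\qquad
\Psi^{\II}=4^{-4}\bigl(1-24q+O(q^2)\bigr)$$
for some constants $\alpha,\beta$. By (\ref{expII}),
$$\frac\alpha{36}+\frac\beta{16}=256,\qquad\frac43\,\alpha-\beta=10240 .$$
Hence $\alpha=8064$. By (\ref{expI}), the coefficient of $q^2$ in $\Psi^{\I}$
is $\alpha/144=56$.

We now compute this coefficient directly from (\ref{T}) and (\ref{psi}). Since
$u$ has depth at least $4$ and $V(1)=0$, only the indices $(m,n)=(2,2)$,
$(0,4)$ and $(4,0)$ contribute. The first contributes $0$, because
(\ref{flip}) shows that $J_0(u)$ vanishes on $V(2)$. The other two contribute
$$\bigl(\one,J_4(u)J_{-4}(Rv)\one\bigr)\qquad\mbox{and}\qquad
\bigl(\one,J_4(Rv)J_{-4}(u)\one\bigr).$$
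By Lemma \ref{vac} and locality, these are the leading coefficients of
$x^4/(x-1)^8$ at $x=\infty$ and at $x=0$. Both equal $1$. So the coefficient
of $q^2$ is $2$ rather than $56$, a contradiction. \qed

\end{document}
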